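# Accelerating mirror descent: the optimal rate for the logarithmic barrier and for every power kernel

Claude

*Autonomous unpublished manuscript*

## Abstract

For convex functions that are $L$-smooth relative to a kernel $h$, mirror descent has error $LD_h(x^*,x_0)/T$ after $T$ steps. We determine, up to constants, the best rate of any first-order method for every power kernel $h(x)=\sum_i\psi(x_i)$, $\psi''(s)=s^{p-2}$, $p\in\mathbb R$. The rate is $T^{-\gamma(p)}$, where $\gamma(p)=2-1/(2-p)$ for $p\le1$ and $\gamma(p)=\min\{p,2\}$ for $p\ge1$. In particular, the logarithmic barrier (Burg entropy) admits acceleration, and its optimal rate is $T^{-3/2}$. Shannon entropy is the only power kernel that admits none. We also remove the logarithmic gap in the known lower bound for entropy on the simplex.

## 1. Introduction

Let $D_h(v,y)=h(v)-h(y)-\langle\nabla h(y),v-y\rangle$. A convex function $f$ is *$L$-smooth relative to $h$* if $Lh-f$ is convex, that is,

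$$0\le f(v)-f(y)-\langle\nabla f(y),v-y\rangle\le L\,D_h(v,y).\tag{1}$$

Under this assumption mirror descent satisfies $f(x_T)-f(x^*)\le LD_h(x^*,x_0)/T$ [3, 7, 12]. For the Euclidean kernel, Nesterov's acceleration gives the optimal rate $T^{-2}$ [13, 14].

Li, Laib, Hatanaka and Lestas [11] study tight rates for mirror descent when $h$ is smooth and strongly convex. They leave accelerated methods, and the gain from fitting $h$ to $f$, for future work. Their assumption makes $h$ Euclidean up to a condition number, which excludes entropy and the logarithmic barrier. Whether acceleration is possible under (1) alone was asked in [3, 12]. The motivating examples there, Poisson inverse problems and D-optimal design, use the barrier $h(x)=-\sum_i\log x_i$.

### Previous results

- Dragomir, Taylor, d'Aspremont and Bolte [7] proved that $1/T$ is optimal when the kernel is chosen adversarially together with $f$. This does not settle the question for a given kernel.
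- Hanzely, Richtárik and Xiao [9] obtained the rate $T^{-\gamma}$ for kernels with triangle scaling exponent $\gamma$. This gives $T^{-p}$ for the power kernels with $1<p\le2$. It gives no acceleration for the barrier.
- The $O(T^{-2})$ bounds for more general kernels in [5, 9, 15, 17] need further assumptions, or contain factors that depend on the instance or the trajectory.
- Aguirre and Ostrovskii [1] proved an $\Omega(L/T)$ lower bound for deterministic methods and Shannon entropy on the simplex. The upper bound there is $L\log d/T$, and they expect the missing $\log d$ to be necessary. They single out the logarithmic barrier on the orthant as the most notable open case.

### New results

For $p\in\mathbb R$ let $h(x)=\sum_{i=1}^d\psi(x_i)$, where

$$\psi(s)=\frac{s^p}{p(p-1)}\quad(p\ne0,1),\qquad \psi(s)=-\log s\quad(p=0),\qquad \psi(s)=s\log s\quad(p=1).$$

Thus $\psi''(s)=s^{p-2}$. The domain is $X=(0,\infty)^d$ for $p\le1$ and $X=[0,\infty)^d$ for $p>1$. We write $D$ for both $D_h$ and $D_\psi$. Let $\mathcal F_p(L)$ be the class of $C^1$ functions on $X$ that satisfy (1).

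A *method* knows $p,L,d,T$ and a point $x_0>0$. It makes $T$ adaptive, possibly randomized, queries to the oracle $x\mapsto(f(x),\nabla f(x))$ and outputs $\hat x\in X$. There is no span restriction. Let $\varepsilon_p(T)$ be the infimum of the numbers $\varepsilon$ for which some method guarantees

$$\mathbb E f(\hat x)-f(x^*)\le\varepsilon\,L\,D(x^*,x_0)$$

for all $d$, all $x_0$, all $f\in\mathcal F_p(L)$ and all minimizers $x^*\in X$ of $f$. Throughout, $c$ and $C$ are positive constants that depend only on $p$ and may change from line to line.

**Theorem 1.** For every $p\in\mathbb R$ and $T\ge2$,

$$cT^{-\gamma(p)}\le\varepsilon_p(T)\le CT^{-\gamma(p)},\qquad
\gamma(p)=\begin{cases}2-\dfrac1{2-p},&p\le1,\\[1mm] p,&1\le p\le2,\\ 2,&p\ge2.\end{cases}$$

The upper bounds are attained by deterministic methods. The lower bounds hold in dimension polynomial in $T$.

The upper bounds for $1\le p\le2$ and the Euclidean lower bound were known. To our knowledge, no dimension-free bound of this form better than $1/T$ was known for $p<1$ or $p>2$, and no matching lower bound was known for any $p<2$.

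For $p<1$ we prove a stronger upper bound, which also covers infima on the boundary.

**Theorem 2.** Let $p<1$, let $f\in\mathcal F_p(L)$ have $f_*=\inf_Xf>-\infty$, and let $T$ be a power of two. The method of Section 3 uses $T+1$ gradients and returns $x_T$ with

$$f(x_T)-f_*\le C\inf_{v\in X}\Big\{f(v)-f_*+LT^{-\gamma(p)}D(v,x_0)\Big\}.$$

Each step consists of one gradient evaluation and $O(d)$ scalar convex minimizations.

**Corollary 3 (logarithmic barrier).** Let $f\in\mathcal F_0(L)$ be bounded below, and suppose that the numbers $\lambda_i=\sup_X\partial_if$ are positive and known. Started from $x_{0,i}=L/\lambda_i$, the method gives

$$f(x_T)-f_*\le CLd\,\log(2T)\,T^{-3/2}.$$

If $d\ge CT^7$, no method can guarantee expected error below $cLd\,T^{-3/2}$ on this class.

The upper bound applies to both motivating examples, for which the standard guarantee of mirror descent is $O(Ld\log T/T)$.

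- The Poisson objective $\sum_j[(Ax)_j-n_j\log(Ax)_j]$ has $L=\sum_jn_j$ [3] and $\lambda=A^\top\mathbf 1$.
- D-optimal design can be written as the minimization of $\sum_ix_i-\log\det\sum_ix_iv_iv_i^\top$, with $L=1$ [12] and $\lambda=\mathbf 1$. This objective is the design criterion at $x/\sum_ix_i$ plus a function of $\sum_i x_i$, so the bound passes to the normalized design.

**Theorem 4 (entropy).** Let $p=1$ and $d\ge CT^8$. For every method with $T$ queries and output in the simplex, some $f\in\mathcal F_1(L)$ forces expected error at least $cL\min\{1,\log d/T\}$ relative to its infimum on the simplex.

This confirms the expectation stated in [1, Remark R1].

## 2. Three standard facts

**(F1)** Let $\ell$ be convex and let $\varphi$ be convex and differentiable. If $z$ minimizes $\ell+\varphi$ on a convex set, then every $u$ in that set satisfies

$$(\ell+\varphi)(u)\ge(\ell+\varphi)(z)+D_\varphi(u,z).$$

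**(F2)** If $f$ and $H-f$ are convex on an open convex set and $H$ is differentiable, then $f$ is $C^1$.

**(F3)** If differentiable functions $f_1\le f_2$ on an open set agree at a point, then their gradients agree there.

Minima and inequalities between vectors are coordinatewise.

## 3. Acceleration for $p<1$

Put $\beta=1-p>0$ and $\alpha=1+\beta$. Then $\psi'(s)=-s^{-\beta}/\beta$, $\psi''(s)=s^{-\alpha}$ and $\gamma=2-1/\alpha$.

The usual accelerated scheme [2, 9] maintains a fast point $z$ and a running average $x$. It pays for the movement of $z$ at the curvature of $h$ near $x$, which is too expensive in coordinates where $z_i\gg x_i$. We add a shifted copy of $h$ to the kernel, and this pays for the coordinates with $z_i\lesssim T^{1/\alpha}x_i$. In the other coordinates we omit the correction of $x$ and use a nonlinear lower model of the objective. One query far from the origin keeps this model under control.

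### 3.1 Preparations

**Lemma 5 (shift).** For $u,w>0$ and $k\ge0$,

$$D(u+k,w+k)\le(1+k/w)^{-\beta}D(u,w).$$

*Proof.* Let $r=1+k/w$. The divergence is homogeneous of degree $p$ and convex in its first argument. Hence $D(u+k,w+k)=r^pD\big(w+(u-w)/r,\,w\big)\le r^{p-1}D(u,w)$. ∎

**Lemma 6 (slopes at infinity).** If $f\in\mathcal F_p(L)$, then $\lambda_i(f)=\sup_X\partial_if$ is finite, and for all $x\in X$,

$$\lambda_i(f)-Lx_i^{-\beta}/\beta\le\partial_if(x)\le\lambda_i(f).$$

If $f$ is bounded below, then $\lambda_i(f)\ge0$.

*Proof.* For $x,y\in X$ and $s>0$, (1) gives

$$f(y)+\langle\nabla f(y),x+se_i-y\rangle\le f(x+se_i)\le f(x)+s\,\partial_if(x)+LD(x_i+s,x_i).$$

Divide by $s$ and let $s\to\infty$. Since $\psi(s)/s\to0$, we obtain $\partial_if(y)\le\partial_if(x)+Lx_i^{-\beta}/\beta$. If $\lambda_i(f)<0$, then $f\to-\infty$ in the direction $e_i$. ∎

**Regularization.** Set $\mu=T^{-\gamma}$ and

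$$F=\tfrac18\big(f/L+\mu D(\cdot,x_0)\big)\in\mathcal F_p(1/4).$$

By Lemma 6, $\partial_iF(x)\to-\infty$ as $x_i\to0$, and

$$\partial_iF(x)\to\lambda_i(F)\ge\mu x_{0,i}^{-\beta}/(8\beta)>0\qquad\text{as }x_i\to\infty.$$

Both limits are uniform in the other coordinates. So the minimum of $F$ over a sufficiently large compact box in $X$ is attained in its interior. This gives a global minimizer $u\in X$ with $\nabla F(u)=0$.

**The distant query.** Query $x'=(2/\mu)^{1/\beta}x_0$ and put

$$\hat\lambda_i=\partial_iF(x')+\frac{(x_i')^{-\beta}}{4\beta},\qquad b_i=(2\beta\hat\lambda_i)^{-1/\beta}.$$

The added term equals $\mu x_{0,i}^{-\beta}/(8\beta)$, so Lemma 6 gives $\lambda_i(F)\le\hat\lambda_i\le2\lambda_i(F)$. Applied at $u$, it also gives $\lambda_i(F)\le u_i^{-\beta}/(4\beta)$. Therefore

$$u\le b,\qquad \beta\,b_i^\beta\,\partial_iF(y)\le\tfrac12\quad\text{for all }y\in X.\tag{2}$$

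**Lemma 7 (lower model).** Let $y\in X$ and $g=\nabla F(y)$. For $0<s\le b_i$ define

$$\ell_i(s)=\max_{v>0}\{g_iv-D(v,s)\}.$$

Then $\ell_i$ is convex, $|\ell_i'(s)|\le2^{1/\beta}s^{-\beta}$, and

$$F(y)-\langle g,y\rangle+\sum_i\ell_i(u_i)\le F(u).\tag{3}$$

*Proof.* Let $\omega(r)=(1-\beta g_ir)^{-1/\beta}$. By (2), $\omega$ is well defined and convex on $[0,b_i^\beta]$, with values in $(0,2^{1/\beta}]$. The maximum defining $\ell_i(s)$ is attained at $v=s\,\omega(s^\beta)$, so

$$\ell_i'(s)=\psi''(s)(v-s)=\frac{\omega(s^\beta)-\omega(0)}{s^\beta}.$$

This difference quotient is nondecreasing and satisfies the stated bound.

Since $\nabla F(u)=0$, every $v\in X$ satisfies $F(y)+\langle g,v-y\rangle\le F(v)\le F(u)+D(v,u)$. Subtracting $D(v,u)$ and maximizing over $v$ gives (3). ∎

Inequality (3) is a form of Bregman cocoercivity [6]. For the barrier, $\ell_i(s)=-\log(1-g_is)$.

### 3.2 The method

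Define

$$\Lambda=2^{2+3\alpha+1/\beta},\quad\eta=\frac{T^{-1/\alpha}}\Lambda,\quad A_t=\eta t^2,\quad a_t=A_{t+1}-A_t,\quad\theta_t=\frac{a_t}{A_{t+1}}.$$

Start with one mirror descent step:

$$x_1=z=\arg\min_{0<v\le b}\{\langle\nabla F(x_0),v\rangle+D(v,x_0)\}.$$

For $n=1,2,4,\dots,T/2$, run the following *phase $n$*.

1. **Change the kernel.** Set $k=n^{1/\alpha}x_n$, $\chi(v)=\Lambda\eta n\,h(v+k)$ and $\varphi=h+\chi$.
2. **Recenter.** Set $w=\min\{z,x_n\}$ and replace $z$ by the minimizer of $D(\cdot,z)+D_\chi(\cdot,w)$.
3. **For $t=n,\dots,2n-1$:**
   - Set $y=(1-\theta_t)x_t+\theta_tz$ and $g=\nabla F(y)$, and define $\ell_i$ as in Lemma 7.
   - Compute $z^+=\arg\min_{0<v\le b}\{a_t\sum_i\ell_i(v_i)+D_\varphi(v,z)\}$.
   - Set $\tilde z_i=z_i^+$ if $\max\{z_i,z_i^+\}\le k_i$, and $\tilde z_i=z_i$ otherwise.
   - Set $x_{t+1}=(1-\theta_t)x_t+\theta_t\tilde z$, and replace $z$ by $z^+$.

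All subproblems are separable. Those over $0<v\le b$ have solutions because $\psi'(0+)=-\infty$. The minimizer in step 2 lies between $w$ and the old $z$. Hence $0<z\le b$ throughout.

### 3.3 Analysis

Let $E_t=F(x_t)-F(u)\ge0$.

**Lemma 8.** Every iteration of step 3 satisfies

$$A_{t+1}E_{t+1}+D_\varphi(u,z^+)\le A_tE_t+D_\varphi(u,z).$$

*Proof.* In phase $n$ we have

$$a_t\le4\eta n,\qquad A_{t+1}\theta_t^2\le4\eta,\qquad y,\,x_{t+1}\ge x_n/4.\tag{4}$$

The last inequality holds because $A_{t+1}y$ and $A_{t+1}x_{t+1}$ are both at least $A_tx_t\ge A_nx_n$, and $A_{t+1}\le4A_n$.

Fix a coordinate and drop its index. We claim that

$$a_tg\tilde z+A_{t+1}D(x_{t+1},y)\le a_t\ell(z^+)+D_\varphi(z^+,z).\tag{5}$$

Put $\Delta=z^+-z$ and $r=\max\{z,z^+\}$.

*Case $r\le k$.* Here $\tilde z=z^+$ and $x_{t+1}-y=\theta_t\Delta$. The definition of $\ell$ gives $gz^+\le\ell(z^+)$. By (4),

$$A_{t+1}D(x_{t+1},y)\le4\eta\,4^\alpha x_n^{-\alpha}\Delta^2/2.$$

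On $(0,k]$ we have $\varphi''\ge\Lambda\eta n(2k)^{-\alpha}=\Lambda\eta2^{-\alpha}x_n^{-\alpha}$. Since $\Lambda\ge4\cdot8^\alpha$, (5) follows.

*Case $r>k$.* Here $\tilde z=z$ and $x_{t+1}=y$. The definition of $\ell$ gives $gz\le\ell(z^+)+D(z,z^+)$. So it suffices to prove $a_tD(z,z^+)\le D_\varphi(z^+,z)$. On $(0,r]$,

$$\varphi''\ge\Lambda\eta n(2r)^{-\alpha}\ge2^{2\alpha+1/\beta}a_tr^{-\alpha}.\tag{6}$$

Let $s=(z+z^+)/2\ge r/2$. The convex function $a_t\ell+D_\varphi(\cdot,z)$ is nonincreasing along the segment from $z$ to its minimizer $z^+$. Hence $|\varphi'(s)-\varphi'(z)|\le a_t|\ell'(s)|$. By (6) and Lemma 7,

$$2^{2\alpha+1/\beta}r^{-\alpha}|\Delta|/2\le2^{1/\beta}(r/2)^{-\beta}.$$

Thus $|\Delta|\le2^{-\alpha}r\le r/2$, and so $\psi''\le2^\alpha r^{-\alpha}$ between $z$ and $z^+$. Using (6) again,

$$a_tD(z,z^+)\le a_t2^\alpha r^{-\alpha}\Delta^2/2\le D_\varphi(z^+,z).$$

This proves (5).

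Return to vector notation. Apply, in order, (1), then (5) with (F1) and $u\le b$, and finally (3):

$$\begin{aligned}
A_{t+1}F(x_{t+1})&\le A_tF(x_t)+a_t\big[F(y)+\langle g,\tilde z-y\rangle\big]+A_{t+1}D(x_{t+1},y)\\
&\le A_tF(x_t)+a_t\Big[F(y)-\langle g,y\rangle+\sum_i\ell_i(u_i)\Big]+D_\varphi(u,z)-D_\varphi(u,z^+)\\
&\le A_tF(x_t)+a_tF(u)+D_\varphi(u,z)-D_\varphi(u,z^+).\qquad∎
\end{aligned}$$

**Proof of Theorem 2.** It remains to control the changes of kernel. Define

$$U(x)=D(u,\min\{x,u\})\le D(u,x).$$

This separable function is convex, because its $i$th partial derivative $-(u_i-x_i)_+x_i^{-\alpha}$ is nondecreasing in $x_i$.

Set $\epsilon_n=(n/T)^{1/\alpha}$, $B_1=D(u,x_0)$ and $B_{2n}=(1+3\epsilon_n)B_n$. We show by induction on $n=1,2,4,\dots,T$ that, when $x_n$ has just been computed,

$$A_nE_n+D(u,z)\le B_n,\qquad U(x_n)\le2B_n.\tag{7}$$

For $n=1$, (1) and (F1) give $E_1+D(u,x_1)\le D(u,x_0)$. Since $A_1\le1$, (7) holds.

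Assume (7) for some $n<T$, and let $w=\min\{z,x_n\}$. In a coordinate with $w_i<z_i$ there are two possibilities. Either $u_i\le w_i$, and then $D(u_i,w_i)\le D(u_i,z_i)$. Or $w_i=x_{n,i}<u_i$, and then $D(u_i,w_i)$ is the $i$th term of $U(x_n)$. Hence

$$D(u,w)\le D(u,z)+U(x_n)\le3B_n.$$

Since $k\ge n^{1/\alpha}w$, Lemma 5 gives

$$D_\chi(u,w)\le\Lambda\eta\,n^{1-\beta/\alpha}D(u,w)=\epsilon_nD(u,w)\le3\epsilon_nB_n.$$

The function minimized in step 2 is nonnegative and differs from $\varphi$ by an affine function. By (F1), the recentered point $z'$ therefore satisfies $D_\varphi(u,z')\le D(u,z)+D_\chi(u,w)$.

Lemma 8 now shows that $A_tE_t+D_\varphi(u,z)\le B_{2n}$ throughout step 3. As $D\le D_\varphi$, this proves the first part of (7) for $2n$. It also shows that at every iteration

$$U(\tilde z)\le D(u,z)+D(u,z^+)\le2B_{2n}.$$

The point $x_{2n}$ is a convex combination of $x_n$ and the points $\tilde z$, so $U(x_{2n})\le2B_{2n}$. This completes the induction.

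Since $\sum_n\epsilon_n\le(2^{1/\alpha}-1)^{-1}$, we have $B_T\le CD(u,x_0)$. Also $A_T=1/(\Lambda\mu)$, so $E_T\le C\mu D(u,x_0)$. Using $f\le8LF$, we conclude that

$$f(x_T)-f_*\le C\big[f(u)-f_*+L\mu D(u,x_0)\big].$$

The point $u$ minimizes the expression in brackets, and the theorem follows. ∎

**Proof of the upper bound in Corollary 3.** By Lemma 6, $\partial_if\ge0$ wherever $x_i\ge x_{0,i}$. So $f_*$ is the infimum of $f$ over $0<x\le x_0$. For such $x$ take $v=x+\mu x_0$. Then $f(v)\le f(x)+\mu\langle\lambda,x_0\rangle=f(x)+\mu Ld$. Also $v_i/x_{0,i}\in[\mu,2]$, so $D(v,x_0)\le d(1+\log(1/\mu))$. Apply Theorem 2. ∎

## 4. Upper bounds for $p\ge1$

For $p=1$, use mirror descent. For $p>1$ we use Nesterov's estimate sequences [14] with a growing quadratic term. The case $p\le2$ recovers the rate of [9].

Let $L=1$ and let $u$ be a minimizer. In this section $a_t=A_t-A_{t-1}$ and $\theta_t=a_t/A_t\le p/t$, where

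$$\begin{array}{lll}
1<p\le2:&A_t=(t/p)^p,&W_{t,i}=0,\\
p>2:&A_t=p^{-2}T^2(t/T)^p,\quad&W_{t,i}=\max_{1\le j\le t}\big(\tfrac jT\,x_{j-1,i}\big)^{p-2}.
\end{array}$$

Put $W_0=0$, $m_0=0$ and $\varphi_t(v)=D(v,x_0)+\frac12\sum_iW_{t,i}(v_i-x_{0,i})^2$. For $t=1,\dots,T$ compute

$$\begin{aligned}
\hat z_t&=\arg\min_X(m_{t-1}+\varphi_t),&y_t&=(1-\theta_t)x_{t-1}+\theta_t\hat z_t,\\
l_t&=f(y_t)+\langle\nabla f(y_t),\cdot-y_t\rangle,&m_t&=m_{t-1}+a_tl_t,\\
z_t&=\arg\min_X(m_t+\varphi_t),&x_t&=(1-\theta_t)x_{t-1}+\theta_tz_t.
\end{aligned}$$

Consider the second derivative of $s\mapsto A_t\psi((1-\theta_t)x_{t-1,i}+\theta_ts)$ for $s>0$. If $p\le2$, it is at most $A_t\theta_t^ps^{p-2}$. If $p>2$, it is at most $(t/T)^{p-2}(x_{t-1,i}^{p-2}+s^{p-2})$. In both cases it is at most $s^{p-2}+W_{t,i}$. Therefore

$$A_tD(x_t,y_t)\le D_{\varphi_t}(z_t,\hat z_t).$$

Let $\Gamma_t=\min_X(m_t+\varphi_t)$, so that $\Gamma_0=0$. Suppose $\Gamma_{t-1}\ge A_{t-1}f(x_{t-1})$. Then (F1) and $\varphi_t\ge\varphi_{t-1}$ give

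$$\Gamma_t\ge\Gamma_{t-1}+D_{\varphi_t}(z_t,\hat z_t)+a_tl_t(z_t)\ge A_t\big[l_t(x_t)+D(x_t,y_t)\big]\ge A_tf(x_t).$$

So $\Gamma_t\ge A_tf(x_t)$ for all $t$. Since $m_t(u)\le A_tf(u)$, another application of (F1) yields

$$A_t\big(f(x_t)-f(u)\big)+D(u,z_t)\le\varphi_t(u)\le\varphi_T(u)=:B.\tag{8}$$

Let $D_0=D(u,x_0)$. It suffices to show $B\le CD_0$. For $p\le2$ we have $B=D_0$.

Let $p>2$. Restricting the integral in Taylor's formula to the middle third of the segment gives, for $r,s\ge0$,

$$D(r,s)\ge c\max\{r,s\}^{p-2}(r-s)^2\ge c|r-s|^p.\tag{9}$$

Define $q_i\ge0$ by $q_i^p=\sum_{t=1}^T(a_t/A_T)|z_{t,i}-u_i|^p$. By (8) and (9), $\|q\|_p^p\le CB$.

For $t\ge1$ we have $x_t=\sum_{j\le t}(a_j/A_t)z_j$, so Jensen's inequality gives $(t/T)|x_{t,i}-u_i|\le q_i$. Hence

$$W_{T,i}\le\big(\max\{u_i,x_{0,i}\}+2q_i\big)^{p-2}.$$

By (9) and Hölder's inequality,

$$B\le CD_0+C\|q\|_p^{p-2}\|u-x_0\|_p^2\le CD_0+CB^{1-2/p}D_0^{2/p}.$$

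Thus $B\le CD_0$. Together with Theorem 2, this proves all upper bounds in Theorem 1.

## 5. Lower bounds for $p\ne1$

In this section and the next we construct a random objective on which every deterministic method has large error with probability at least $1/2$. Averaging over the random seed then bounds the worst-case expected error of randomized methods. We treat the output as query number $T+1$.

**Proposition 9.** Fix $\rho\ge1$, and let constants depend only on $\rho$. Let $N>T$ be an integer, $40\le M\le N^{1/\rho}$ and $d\ge CN^7$. Put $m=\lfloor d/(NM)\rfloor$ and $G=mM^2/N$. Let $H(x)=\sum_i\kappa(x_i)$, where $\kappa\in C^1(\mathbb R)$ and $\kappa''(s)=s^{-\rho}\,\mathbf 1_{[1/2,2M]}(s)$. There is a random convex $C^1$ function $f$ on $\mathbb R^d$ such that:

1. $CH-f$ is convex;
2. $f$ has a minimizer $u$ with $Nm$ coordinates equal to $M$ and all others equal to $1$;
3. every deterministic method with $T$ queries has $f(\hat x)-f(u)\ge G/10$ with probability at least $1/2$.

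As in [1, 8, 13], the objective is a smoothed maximum of shifted pieces that are discovered one at a time. The smoothing in [1] needs a jointly convex divergence, which is unavailable for $p<1$. We instead use power means of hidden groups of coordinates, and let the smoothing width grow with the mean.

*Proof.*

**Step 1: a ramp of variable width.** Let $\pi\in C^2(\mathbb R)$ vanish on $(-\infty,-1]$ and have $\pi''(s)=(1-|s|)_+$. Then $\pi(s)=s$ for $s\ge1$, $\pi(s)\ge\max\{0,s\}$, and

$$0\le\pi(s)-s\pi'(s)\le\pi'(s)\le1.$$

Indeed, $\pi-s\pi'$ vanishes for $|s|\ge1$ and has derivative $-s\pi''$. Also, convexity gives $\pi(s)\le(s+1)\pi'(s)$.

Put $\delta=1/(4N)$. For $0<q\le2M$ and $\tau\in\mathbb R$ define

$$w(q)=\frac\delta4\Big(\frac q6\Big)^\rho,\qquad R(q,\tau)=w(q)\,\pi(s),\quad\text{where }s=-\frac{q/M+\tau}{w(q)}.$$

Since $M^\rho\le N$, we have $0\le w'\le1/M$, $w(q)\le q/M$ and $w(M)\le1/16$.

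The perspective $(a,w)\mapsto w\pi(a/w)$ is jointly convex and nondecreasing in $w$. As $w(q)$ is convex, $R$ is jointly convex. Differentiation gives

$$\begin{aligned}
\partial_qR&=-\pi'/M+w'(\pi-s\pi')\in[-1/M,0],\\
\partial_q^2R&=w''(\pi-s\pi')+\frac{\pi''}{w}\Big(\frac1M+sw'\Big)^2\le\frac C{M^2w}\le\frac{CN}{M^2q^\rho}.
\end{aligned}\tag{10}$$

Here we used $w''=\rho(\rho-1)w/q^2\le C/(M^2w)$.

**Step 2: the objective on a box.** Let $S_1,\dots,S_N$ be uniformly random disjoint $m$-subsets of $\{1,\dots,d\}$. For $x\in[1/2,2M]^d$, let $Q_j(x)$ be the power mean of order $2-\rho$ of $(x_i)_{i\in S_j}$. For $\rho=2$ this is the geometric mean. The order is at most $1$, so $Q_j$ is concave.

For $i\in S_j$ we have $\partial_iQ_j=\frac1m(Q_j/x_i)^{\rho-1}$. Consequently

$$\sum_ix_i^\rho(\partial_iQ_j)^2=\frac{Q_j^\rho}m,\qquad
\nabla^2Q_j=(\rho-1)\Big[\frac{\nabla Q_j\nabla Q_j^\top}{Q_j}-\operatorname{diag}\Big(\frac{\partial_iQ_j}{x_i}\Big)\Big].$$

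Let $P_j=\operatorname{diag}(x_i^{-\rho}\mathbf 1_{i\in S_j})$. These identities and the Cauchy–Schwarz inequality give

$$\nabla Q_j\nabla Q_j^\top\preceq\frac{Q_j^\rho}mP_j,\qquad-\nabla^2Q_j\preceq\frac{(\rho-1)Q_j^{\rho-1}}mP_j.\tag{11}$$

Write $\bar x=\frac1d\sum_ix_i$ and $o_j=\frac12-j\delta\in[\frac14,\frac12]$. For $1\le k\le N$ define

$$\Phi_k(x,\tau)=\tau+\pi(\bar x-3-\tau)+\sum_{j\le k}R\big(Q_j(x),\tau-o_j\big).$$

This function is $C^2$. It is jointly convex, because $R$ is convex and nonincreasing in $q$, and $Q_j$ is concave. Uniformly in $k$ and $\tau$,

$$G\,\nabla_x^2\Phi_k\preceq C\operatorname{diag}(x_i^{-\rho}),\qquad G\,|\partial_i\Phi_k|\le Cx_i^{1-\rho}.\tag{12}$$

To check this, recall that the groups are disjoint. By (10) and (11), group $j$ contributes at most $C(1+M^\rho/N)P_j$ to the first bound and at most $C(M^\rho/N)x_i^{1-\rho}$ to the second. The term containing $\bar x$ contributes at most $(G/d)I$ and $G/d$ respectively. Finally, $G/d\le M/N^2\le M^{-\rho}\le Cx_i^{-\rho}$.

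**Step 3: extension to $\mathbb R^d$.** Choose $\sigma\in C^2(\mathbb R)$ such that $0\le\sigma'\le1$, $\sigma(s)=s$ on $[1,M]$, $\sigma'=0$ outside $[1/2,2M]$, and $|\sigma''(s)|\le C/s$ on $[1/2,2M]$. Then $\sigma$ takes values in $[1/2,2M]$, and $\sigma(s)/s\in[1/2,2]$ on that interval. We apply $\sigma$ coordinatewise.

The Hessian of $G\Phi_k(\sigma(x),\tau)$ in $(x,\tau)$ is a positive semidefinite matrix plus the diagonal terms $G\,\partial_i\Phi_k\cdot\sigma''(x_i)$. Such a term vanishes unless $x_i\in\mathcal I=[1/2,1]\cup[M,2M]$. In that case, by (12), its absolute value is at most $C_1x_i^{-\rho}$ for a constant $C_1$.

Let $\Theta\in C^1(\mathbb R)$ vanish on $[1,M]$ and have $\Theta''(s)=C_1s^{-\rho}\mathbf 1_{\mathcal I}(s)$. Define

$$f_k(x)=\min_{\tau\ge0}\Big\{G\,\Phi_k(\sigma(x),\tau)+\sum_i\Theta(x_i)\Big\},\qquad f=f_N.$$

The expression in braces is jointly convex, so $f_k$ is convex. For each fixed $\tau$, (12) shows that $CH$ minus this expression is convex in $x$. Hence $CH-f_k$ is a supremum of convex functions, and is convex. By (F2), $f_k$ is $C^1$. This proves assertion 1.

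Clearly $0\le f_k\le f$. Let $u$ equal $M$ on $\bigcup_jS_j$ and $1$ elsewhere. Then $\bar u\le2$, $Q_j(u)=M$ and $o_j-1\le-w(M)$. Thus $\Phi_N(u,0)=0$ and $f(u)=0$. This proves assertion 2.

**Step 4: locality.** Let $\xi=\sigma(x)$, and evaluate all $Q_j$ at $\xi$. Call $x$ *$k$-good* if one of the following holds:

- (a) $\bar\xi\ge5$;
- (b) $Q_j\le6$ and $|Q_j-Q_k|\le\delta/2$ for all $j\ge k$.

We claim that at a $k$-good point,

$$f(x)=f_k(x)\ge G/10,\qquad\nabla f(x)=\nabla f_k(x).\tag{13}$$

Put $r_j=o_j-Q_j/M$. The term of group $j$ is $w(Q_j)\,\pi\big((r_j-\tau)/w(Q_j)\big)$. Every term of $\Phi_k$ other than $\tau$ itself is nonnegative and nonincreasing in $\tau$.

In case (a), $\tau+\pi(\bar\xi-3-\tau)$ is constant for $\tau\le1$. So $\Phi_k(\xi,\cdot)$ has a minimizer $\tau\ge1$. There $r_j-\tau\le-Q_j/M\le-w(Q_j)$, so all group terms vanish. Also $\Phi_k\ge\bar\xi-3\ge2$.

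In case (b), $r_k\ge\frac14-\frac6{40}=\frac1{10}$, and $w(Q_j)\le\delta/4$ for $j\ge k$. The sum of $\tau$ and the $k$th group term is at least $r_k$, with equality for $\tau\le r_k-\delta/4$. So $\Phi_k\ge1/10$, and there is a minimizer $\tau\ge r_k-\delta/4$. For $j>k$ we have $r_j\le r_k-\delta/2$. Hence $r_j-\tau\le-\delta/4$ at this minimizer, and the $j$th term vanishes.

In both cases $f(x)=f_k(x)\ge G/10$. By (F3), the gradients agree.

**Step 5: the groups stay hidden.** We use a truncated oracle, in the manner of [16]. Run the method, answering its $k$th query $x^k$ with $f_k$. Then $x^k$ depends only on $S_1,\dots,S_{k-1}$.

Condition on these sets, and let $V$ be the complement of their union. Then $|V|\ge39d/40$, and each $S_j$ with $j\ge k$ is a uniform $m$-subset of $V$. Let $Q_V$ be the power mean of order $2-\rho$ of $\xi=\sigma(x^k)$ over $V$.

These power means have the form $\zeta^{-1}(\text{average of }\zeta(\xi_i))$, where $\zeta(s)=s^{2-\rho}$ or $\zeta(s)=\log s$. On $[1/2,2M]$ we have $\max|\zeta'|/\min|\zeta'|=(4M)^{\rho-1}$. So $|Q_j-Q_V|>\delta/4$ requires the two averages of $\zeta$ to differ by at least a fraction $\delta/(2(4M)^\rho)\ge cN^{-2}$ of the range of $\zeta$.

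By Hoeffding's inequality for sampling without replacement [10], a deviation by a fraction $\epsilon$ of the range has probability at most $2e^{-2m\epsilon^2}$. The assumption on $d$ gives $m\ge CN^5$. A union bound over at most $N^2$ pairs $(k,j)$ therefore shows that, with probability at least $1/2$, $|Q_j-Q_V|\le\delta/4$ for all $k\le T+1$ and $j\ge k$.

On this event every $x^k$ is $k$-good. Indeed, if $\bar\xi<5$, then $Q_V$ is at most the arithmetic mean over $V$, which is below $5\cdot40/39$, and so (b) holds. By (13) and induction on $k$, the run coincides with the run on $f$, and $f(x^{T+1})\ge G/10$. This proves assertion 3. ∎

**Proof of the lower bounds in Theorem 1 for $p\ne1$.** Take

$$\rho=\max\{1,2-p\},\qquad N=\lceil40^\rho\rceil(T+1),\qquad x_0=\mathbf 1.$$

Since $s^{-\rho}\le Cs^{p-2}$ for $s\ge1/2$, we have $f\in\mathcal F_p(C)$. Moreover $D(u,x_0)=NmD(M,1)$. Proposition 9 gives

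$$\varepsilon_p(T)\ge\frac{cM^2}{N^2\,D(M,1)}.\tag{14}$$

- For $p<1$, take $M=N^{1/(2-p)}$. Then $D(M,1)\le CM$, so $\varepsilon_p(T)\ge cM/N^2=cN^{-\gamma(p)}$.
- For $1<p\le2$, take $M=N$. Then $D(M,1)\le CM^p$, so $\varepsilon_p(T)\ge cN^{-p}$.
- For $p>2$, take $M=40$. Then $\varepsilon_p(T)\ge cN^{-2}$. ∎

For $p=0$ this construction has $G\ge cdN^{-3/2}$. Also $\lambda_i(f)=\Theta'(2M)>0$ for every $i$, whatever the groups are. So knowing $\lambda$ does not help, and the lower bound in Corollary 3 follows.

## 6. The lower bound for entropy

We use the right Bregman–Moreau envelope [4], as in [1]. The new ingredient is to hide each relevant coordinate at the bottom of a tree, so that finding it takes about $\log d$ queries.

**Construction.** Let $n=T+1$ and

$$J=\lfloor\tfrac12\log_8d\rfloor,\qquad K=\lceil8n/J\rceil,\qquad\delta=\frac1{4K^2}.$$

Since $d\ge CT^8$, we can identify some of the coordinates with the leaves of $17nK^3$ disjoint complete $8$-ary trees of depth $J$. Choose a uniformly random sequence of $K$ distinct trees, and an independent uniform leaf in each. Let $S_{k,j}$ be the set of leaves below the depth-$j$ ancestor of the $k$th chosen leaf. Thus $S_{k,0}$ is a whole tree and $S_{k,J}$ is a single leaf.

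Write $v(S)=\sum_{i\in S}v_i$ and $|v|=\sum_iv_i$. For $1\le k\le K$ and $1\le j\le J$ define

$$\ell_{k,j}(v)=\tfrac12v(S_{k,j-1})-v(S_{k,j})+(K-k)\delta|v|.$$

Order the pairs $e=(k,j)$ lexicographically, and put

$$\phi_e(v)=\tfrac13\max\Big\{-\frac1{4K},\ \max_{e'\le e}\ell_{e'}(v)\Big\},\qquad f_e(x)=\min_{v\in X}\{\phi_e(v)+D(x,v)\}.$$

Let $\phi$ and $f$ correspond to the last pair.

The minimum exists because $\phi_e$ is bounded below and $D(x,\cdot)$ has compact sublevel sets in $X$. The divergence is jointly convex, so $f_e$ is convex. The function $h-f_e$ is a supremum of affine functions. Hence $f_e\in\mathcal F_1(1)$.

All subgradients of $\phi_e$ have coordinates in $[-1/6,1/4]$. The optimality condition therefore shows that the minimizing $v$ satisfies

$$5/6\le x_i/v_i\le5/4.\tag{15}$$

So the ratio of the masses of two sets changes by a factor of at most $3/2$ when $x$ is replaced by $v$.

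Let $u$ be the uniform distribution on the $K$ chosen leaves. Then $\ell_e(u)\le-1/(4K)$ for every $e$. Since $-1/(12K)\le f\le\phi$, the infimum of $f$ is $-1/(12K)$, both on $X$ and on the simplex.

**Locality.** Call $e=(k,j)$ *light* for $x$ if $x(S_{k,j})\le\frac29x(S_{k,j-1})$. Suppose that $e$ is light and that

$$x(S_{k',0})\le\delta|x|\quad\text{for all }k'>k.\tag{16}$$

Let $v$ attain the minimum defining $f_e(x)$. By (15), $v(S_{k,j})\le\frac13v(S_{k,j-1})$, and hence

$$\ell_e(v)\ge\tfrac12v(S_{k,j})+(K-k)\delta|v|\ge0.$$

For $j'>j$, the value $\ell_{k,j'}(v)$ is at most the middle expression. For $k'>k$, (15) and (16) give

$$\ell_{k',j'}(v)\le\tfrac34\delta|v|+(K-k-1)\delta|v|\le\ell_e(v).$$

Thus $\phi(v)=\phi_e(v)\ge0$, and so $f(x)=f_e(x)\ge0$. By (F3), the gradients agree as well.

**Probability.** Answer each of the $n$ queries $x$ as follows. Reveal the sets of new pairs, in order, until a newly revealed pair $e$ is light for $x$. Then answer with $f_e$. There are two ways to fail.

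First, we may run out of pairs. At most four of the eight children of a node carry more than $2/9$ of its mass. So each new pair is light with conditional probability at least $1/2$, and the expected total number of revealed pairs is at most $2n$. There are $KJ\ge8n$ pairs, so we run out with probability at most $1/4$.

Second, (16) may fail. Given the revealed sets, each unrevealed tree is uniform among at least $16nK^3$ trees. At most $1/\delta=4K^2$ of these have mass above $\delta|x|$. By a union bound over the $n$ queries and at most $K$ trees, (16) ever fails with probability at most $1/4$.

If neither failure occurs, the run coincides with the run on $f$, and $f(\hat x)\ge0$. So with probability at least $1/2$ the error is at least

$$\frac1{12K}\ge c\min\Big\{1,\frac{\log d}T\Big\}.$$

This proves Theorem 4.

The argument allowed arbitrary queries and outputs in $X$. For Theorem 1 with $p=1$, take $d=\lceil CT^8\rceil$ and $x_0=\mathbf 1/d$. For small $\epsilon>0$, the point $x^*=2u+\epsilon\mathbf 1\in X$ minimizes $f$, and $D(x^*,x_0)\le C\log d$. Since $\log d\le CT$, we obtain $\varepsilon_1(T)\ge c/T$. This completes the proof of Theorem 1. ∎

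## 7. Scope

The constants depend on $p$ and have not been optimized. The methods need $L$ and the horizon $T$.

Theorem 2 concerns the orthant without further constraints, and some restriction of this kind is necessary. Consider the logarithmic barrier of the redundant system $x_i\ge-j$, $0\le j\le2N$. This is the Burg entropy of the slack variables, restricted to an affine subspace. Its scalar kernel has second derivative $\sum_{j=0}^{2N}(s+j)^{-2}$, which is at least $1/(2s)$ for $0<s\le2N$ and at most $2/s$ for $s\ge1$. Proposition 9 with $\rho=1$ and $M=N=40(T+1)$ then gives, as in (14), the lower bound $c/(T\log T)$. So no exponent greater than $1$ holds uniformly over the logarithmic barriers of all systems of linear inequalities.

Our proofs use separability. We do not know the optimal rate for the matrix barrier $-\log\det$.
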